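\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\Proba}{\mathsf P}
\newcommand{\Mean}{\mathsf E}
\newcommand{\bk}{\mathbf k}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}

\begin{document}

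\title{Basko's Time Scale for Relaxation in Disordered Anharmonic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the disordered nonlinear Schr\"odinger lattice with weak hopping $\tau$ and weak nonlinearity $\rho$, in thermal equilibrium.
We prove that the action of a typical site stays frozen for a time $\exp(c\ln^2(1/\tau)\ln(1/\rho))$, in every dimension and uniformly in the volume.
Up to the constant $c$, this is the time scale predicted by Basko's theory of weak chaos. The result also holds for Klein-Gordon lattices.
In one dimension, we show that transport over long distances is much slower than that theory predicts: the finite-time conductivity falls to a stretched exponential of the couplings.
\end{abstract}

\section{Introduction}

A strongly disordered harmonic lattice never relaxes, because its modes are localized \cite{anderson}.
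A small anharmonicity is believed to restore relaxation and transport.
How long this takes is the central quantitative question of the subject. The answer governs both the conductivity at low density and the spreading of a wave packet, whose density decreases as it expands.

Simulations have long pointed to power laws \cite{pikovsky,flach}, while theorems point to something slower.
In equilibrium, relaxation and transport take longer than any inverse power of the small parameter \cite{huveneers,drh,dhp}.
For data of finite mass, localization persists for all polynomial times \cite{wang_zhang}, and even up to $\exp(c\ln^2(1/\epsilon)/\ln\ln(1/\epsilon))$, where $\epsilon$ is the size of the couplings \cite{csz}.
De Roeck, Giacomin, Hannani and Huveneers \cite{dghh} showed that, in a chain without harmonic coupling, the maximum of a packet needs a time at least $\exp(c\ln^{4/3}(1/\epsilon))$ to fall to the level $\epsilon$.

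None of these bounds reaches the conjectured scale.
Basko \cite{basko} studied the discrete nonlinear Schr\"odinger (DNLS) chain with hopping $\tau\ll1$ and nonlinear frequency shift $\rho\ll1$.
From a heuristic analysis of the Arnold diffusion driven by migrating chaotic spots, he obtained the conductivity
\begin{equation}\label{eq: basko}
    \sigma \;\sim\; \exp\Big(-C'\,\ln^2\frac1{\tau^p\rho}\,\ln\frac1\rho\Big), \qquad \tfrac12\le p\le3,
\end{equation}
where $C'$ is of order one as long as $\ln(1/\rho)/\ln(1/\tau)$ is bounded.
This formula is the origin of the conjectured law $\exp(C\ln^{1/3}t)$ for the width of a packet.

There is a simple reason why non-resonant expansions produce at most two logarithms.
At order $n$, there are exponentially many combinations of frequencies near any site.
Once $n$ exceeds a multiple of $\ln(1/\rho)$, some of them are smaller than the nonlinear shift, and the expansion stops with a remainder of size $\tau^{cn}$.
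Beyond this order, resonances are available everywhere. The motion of the actions switches them on and off, so that chaos can invade a region from its boundary.

In this paper we control this invasion and prove that relaxation is at least as slow as in \eqref{eq: basko}, with the predicted dependence on each of the two parameters (Theorem~\ref{th: main}).
The result concerns the action of a typical site and holds in every dimension.
We also find that \eqref{eq: basko} does not describe transport over very long distances in one dimension. Rare stretches of nearly constant potential make the chain subdiffusive up to stretched-exponential times (Theorem~\ref{th: one dimension}).

The proof of Theorem~\ref{th: main} combines a Birkhoff normal form with an argument of Nekhoroshev type. Morbidelli and Giorgilli \cite{morbidelli} used this combination for finitely many degrees of freedom.
From De Roeck and Huveneers \cite{drh} we take the idea that, in an extended system, one should look for functions that are invariant under the resonant dynamics except where many resonances meet. Their construction works at a fixed order.
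Our main new tool is a variational construction of such a function. It handles about $\ln(1/\tau)$ simultaneous resonances of growing order, for an integrable part that is not quadratic.
The weighting of resonances by lattice volumes is borrowed from P\"oschel \cite{poschel}.
Theorem~\ref{th: one dimension} combines averaging over one fast frequency, in the spirit of \cite{bgg,carati}, with a rare-region argument as in \cite{dho}.

Our results are one-sided and concern finite times. We do not prove that relaxation takes place, nor the law $\exp(C\ln^{1/3}t)$ for a packet spreading into the vacuum.

\section{Model and Results}

Let $d\ge1$ and let $\Lambda\subset\Z^d$ be finite. Distances in $\Z^d$ are measured in the $\ell^1$ norm.
For $\psi\in\C^\Lambda$, we call $I_x=|\psi_x|^2$ the \emph{action} at $x$, and we set
\begin{equation}\label{eq: hamiltonian}
    H(\psi) \;=\; \sum_{x\in\Lambda}\Big(V_xI_x+\frac\rho2I_x^2\Big)+\tau\sum_{\{x,y\}}|\psi_x-\psi_y|^2,
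    \qquad \tau,\rho>0 .
\end{equation}
The last sum runs over pairs of nearest neighbors in $\Lambda$.
The $V_x$ are i.i.d.\ with a bounded density supported in $[1,2]$. We write $\Proba$ and $\Mean$ for the probability and expectation over the disorder.
The dynamics is $\imag\,\dd\psi/\dd t=\nabla_{\overline\psi}H$, so that observables evolve as $\dd O/\dd t=\{H,O\}$ with
\[
    \{f,g\} \;=\; \imag\big(\nabla_\psi f\cdot\nabla_{\overline\psi}g-\nabla_{\overline\psi}f\cdot\nabla_\psi g\big).
\]
For $0\le\beta\le1$, the flow preserves the Gibbs probability measure
\[
    \mu(\dd\psi) \;\propto\; \exp\Big(-\sum_xI_x-\beta H\Big)\,\dd\psi .
\]
Its expectation is denoted by $\langle\cdot\rangle$. The actions are of order one under $\mu$, so $\rho$ is the typical nonlinear frequency shift, as in \eqref{eq: basko}.

\begin{theorem}\label{th: main}
Let $b\ge1$. There are constants $C_0$ and $c$ such that the following holds for $\tau$ small enough and
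\begin{equation}\label{eq: regime}
    \tau^b \;\le\; \rho \;\le\; (\ln(1/\tau))^{-C_0}.
\end{equation}
Set
\[
    T \;=\; \exp\Big(c\,\ln^2\frac1\tau\,\ln\frac1\rho\Big).
\]
For any $\Lambda$ and any $x\in\Lambda$, with $\Proba$-probability at least $1-\rho^c$, there is a smooth function $\cI_x$ of the variables within distance $\lceil\ln^4(1/\tau)\rceil$ of $x$ such that
\begin{equation}\label{eq: quasi conserved}
    \sup|\cI_x-I_x| \;\le\; \tau^{1/2},
    \qquad
    \big\langle\{H,\cI_x\}^2\big\rangle^{1/2} \;\le\; T^{-3}.
\end{equation}
On the same event,
\begin{equation}\label{eq: frozen}
    \mu\Big(\sup_{0\le t\le T}|I_x(t)-I_x(0)|>3\tau^{1/2}\Big) \;\le\; \frac1T .
\end{equation}
\end{theorem}

\begin{remark}
In the regime \eqref{eq: regime}, $\ln T$ is comparable to the exponent in \eqref{eq: basko}. For $\rho=\tau$ we get $T=\exp(c\ln^3(1/\tau))$.
\end{remark}

\begin{remark}\label{rem: kg}
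Theorem~\ref{th: main} holds, with $\rho=\tau$ and $\mu\propto\ed^{-H}$, for the Klein-Gordon lattice
\begin{equation}\label{eq: kg}
    H \;=\; \sum_x\Big(\frac{p_x^2+V_x^2q_x^2}2+\frac\tau4q_x^4\Big)
    +\tau\sum_{\{x,y\}}\Big(\frac{g_1}2(q_x-q_y)^2+\frac{g_2}4(q_x-q_y)^4\Big),
\end{equation}
where $0\le g_1\le1$, the coupling $g_2\ge0$ is below a constant, and $I_x=(p_x^2+V_x^2q_x^2)/2V_x$.
See Section~\ref{sec: kg}.
For $g_1=0$, a rescaling turns this into a system with fixed couplings at temperature $\tau$. In $d=1$ it is the chain of \cite{dghh} with an added onsite quartic term.
\end{remark}

We now take $d=1$. The current into the half-line $y\ge x$ is $j_x=\{H,\sum_{y\ge x}I_y\}$, a function of $\psi_{x-1}$ and $\psi_x$.
With $\Lambda=\{1,\dots,N\}$, the Green-Kubo conductivity at time $t$ is
\[
    \sigma(t) \;=\; \limsup_{N\to\infty}\frac1{2Nt}\,\Mean\Big\langle\Big(\int_0^t\dd s\sum_{x=2}^Nj_x(s)\Big)^2\Big\rangle .
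\]
For a solution in $\ell^2(\Z)$, we also consider the second moment $q_2(t)=\sum_xx^2I_x(t)$.

\begin{theorem}\label{th: one dimension}
Let $d=1$ and $0<\kappa<1$, and let $\epsilon=\max(\tau,\rho)$ be small enough. There is a constant $C$ such that, for $1\le t\le\exp(\epsilon^{-\kappa/60})$:
\begin{enumerate}
    \item $\sigma(t)\le Ct^{\kappa-1}$.
    \item Every solution on $\Z$ with $\sum_xI_x\le1$ satisfies $q_2(t)\le C(q_2(0)+\mathsf X^2t^\kappa)$. Here $\mathsf X$ depends only on the disorder and has an exponential tail.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{basko}, diffusion with the conductivity \eqref{eq: basko} is predicted on all lengths above $\exp(C'\ln^2(1/\tau^p\rho))$.
For $\rho=\tau=\epsilon$, this would give $\sigma(t)\approx\exp(-C\ln^3(1/\epsilon))$ after a quasi-polynomial time.
The first item rules this out, since $\sigma(t)$ falls below $\exp(-\epsilon^{-c})$. We make no claim on the limit $t\to\infty$.
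\end{remark}

\begin{remark}
The proof of Theorem~\ref{th: one dimension} applies unchanged to the DNLS chain of \cite{dghh}, with coupling $\epsilon|\psi_x-\psi_{x+1}|^4$.
A bound $t^\kappa$ on $q_2$ for all times is known when the nonlinearity decays in space \cite{bourgain_wang}.
The preprint \cite{cong_shi} announces the removal of that assumption; we do not rely on it.
\end{remark}

Throughout, constants are positive and may depend on $d$, $b$, $\kappa$ and the law of the disorder. They never depend on $\Lambda$, $x$, $\beta$, $\tau$ or $\rho$.
The values of $C$ and $c$ may change from line to line.

\section{A Priori Bounds and Perturbative Expansion}

\subsection{The Gibbs Measure}
The function $H$ is even and convex. Hence $\mu$ has an even, log-concave density with respect to a product Gaussian measure.
For such measures, the Brascamp-Lieb inequalities \cite[Theorems 4.1 and 5.1]{brascamp} give
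\begin{equation}\label{eq: gibbs}
    \Var_\mu f \;\le\; C\langle|\nabla f|^2\rangle,
    \qquad
    \langle|\psi_y|^p\rangle \;\le\; (Cp)^{p/2}\quad(p\ge1).
\end{equation}
In particular $\mu(|\psi_y|\ge s)\le C\ed^{-cs^2}$.

\subsection{Harmonics}
The torus acts on phase space by $\psi_y\mapsto\ed^{\imag\theta_y}\psi_y$.
A function has \emph{harmonic} $k$, an integer vector, if this action multiplies it by $\ed^{\imag k\cdot\theta}$.
We write $f_k$ for the component of $f$ with harmonic $k$. It is obtained by averaging over the torus, so $\|f_k\|\le\|f\|$ for any invariant norm.
Harmonics add under Poisson brackets, and
\begin{equation}\label{eq: bracket with actions}
    \{f_k,g(I)\} \;=\; \imag\,(k\cdot\nabla g(I))\,f_k .
\end{equation}

\subsection{Approximately Conserved Quantities}
Both theorems use the following version of the Lie transform of \cite{giorgilli}.
Let $m\ge1$, $B\ge3m$ and $0<\nu\le1$. Suppose we are given norms $\|\cdot\|_0\le\dots\le\|\cdot\|_{m+1}$ and smooth functions $h,Q_1,\dots,Q_m$ such that
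\begin{equation}\label{eq: hypothesis 1}
    \|\{f,g\}\|_{p-1} \;\le\; B\|f\|_p\|g\|_p,
    \qquad
    \|Q_i\|_{m+1} \;\le\; (\nu B^{-4})^i .
\end{equation}
Set $E_0=\mathrm{Id}$. For $i=1,\dots,m$ in turn, define
\[
    \Psi_i \;=\; iQ_i-\sum_{j=1}^{i-1}\big(\{\chi_j,Q_{i-j}\}+E_{i-j}Z_j\big),
\]
assume that we can find $\chi_i$ and $Z_i$ with
\begin{equation}\label{eq: hypothesis 2}
    \{\chi_i,h\}+Z_i \;=\; \Psi_i,
    \qquad
    \|\chi_i\|_p,\ \|Z_i\|_p \;\le\; B\|\Psi_i\|_p\quad\text{for all }p,
\end{equation}
and set $E_if=\frac1i\sum_{j=1}^i\{\chi_j,E_{i-j}f\}$.

\begin{lemma}\label{lem: expansion}
For $1\le i\le m$ and $i\le p\le m+1$,
\begin{equation}\label{eq: bound E}
    \|E_if\|_{p-i} \;\le\; B^{-2}\nu^i\|f\|_p .
\end{equation}
If $F$ Poisson commutes with $h,Z_1,\dots,Z_m$ on an open set, then $\widetilde F=\sum_{j=0}^mE_jF$ satisfies, on that set,
\begin{equation}\label{eq: remainder}
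    \Big\{h+\sum_{i=1}^mQ_i,\widetilde F\Big\} \;=\; \sum_{\substack{1\le i,j\le m\\ i+j>m}}\{Q_i,E_jF\}.
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{eq: bound E} by induction, together with
\begin{equation}\label{eq: bound chi}
    \|\chi_i\|_{m+2-i},\ \|Z_i\|_{m+2-i} \;\le\; B^{-3}\nu^i .
\end{equation}
We have $\|\Psi_1\|_{m+1}\le B^{-4}\nu$. For $i\ge2$, the bounds at lower orders give
\[
    \|\Psi_i\|_{m+2-i} \;\le\; m(B^{-8}+B^{-6}+B^{-5})\nu^i \;\le\; B^{-4}\nu^i .
\]
Thus \eqref{eq: hypothesis 2} yields \eqref{eq: bound chi}.
Each term in the average defining $E_if$ is then bounded by $B\|\chi_j\|_{p-i+1}\|E_{i-j}f\|_{p-i+1}\le B^{-2}\nu^i\|f\|_p$, which gives \eqref{eq: bound E}.

For \eqref{eq: remainder}, we use formal series in $z$. Put
\[
    \mathcal L=\sum_{j=1}^mz^{j-1}\{\chi_j,\cdot\},
    \qquad
    \mathcal H=h+\sum_{i=1}^mz^iQ_i,
    \qquad
    \mathcal Z=h+\sum_{i=1}^m\frac{z^i}iZ_i .
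\]
The solution of $E'=\mathcal LE$ with $E(0)=\mathrm{Id}$ has first coefficients $E_0,\dots,E_m$.
By the Jacobi identity, $E\{f,g\}=\{Ef,Eg\}$.
The equations in \eqref{eq: hypothesis 2} say that $\mathcal L\mathcal H+E\mathcal Z'-\mathcal H'=O(z^m)$.
Hence $Y=E\mathcal Z-\mathcal H$ satisfies $Y(0)=0$ and $Y'=\mathcal LY+O(z^m)$, so that $Y=O(z^{m+1})$.
The coefficients of $E$ are differential operators. On the open set we therefore have
\[
    \{\mathcal H,EF\} \;=\; E\{\mathcal Z,F\}+O(z^{m+1}) \;=\; O(z^{m+1}).
\]
So the terms of total order at most $m$ cancel in the left-hand side of \eqref{eq: remainder}.
\end{proof}

\section{Removing the Low Orders}\label{sec: low orders}

\subsection{Choice of Parameters}
Until the end of Section~\ref{sec: concluding}, we fix $x\in\Lambda$, write $\lambda=\ln(1/\tau)$, and set
\[
    n=\lfloor c_1\ln(1/\rho)\rfloor,
    \qquad m=\lfloor c_2\lambda\rfloor,
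    \qquad \delta=\rho^{1/(20b)},
    \qquad \alpha=\tau^{3/4},
    \qquad \eta=\tau^{n/28}.
\]
Note that $\delta\ge\tau^{1/20}$ and $\alpha^n=\eta^{21}$.
The disorder lets us remove $n$ orders in $\tau$. The resonances that remain are treated as having width $\eta$, and we will control fewer than $m$ of them at a time.
The final error is $\eta^{cm}=\tau^{cnm}$, which accounts for the three logarithms.

We work in the window $W=\{y\in\Lambda:|y-x|\le L\}$ with $L=\lceil\lambda^4\rceil$, and with amplitudes up to a multiple of $r=\lambda^2$.
We choose $c_1$ and $c_2$ small and then $C_0$ large, so that $n,m\le\lambda$ and
\begin{equation}\label{eq: parameters}
    \lambda^C\le\ed^n,
    \qquad C^n\le\delta^{-1/2},
    \qquad C^{mn}\le\eta^{-1/8}
\end{equation}
for each of the finitely many constants $C$ that appear below in such expressions. These constants do not depend on $c_1,c_2,C_0$.
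Both $n$ and $m$ diverge as $\tau\to0$. In particular $\eta\le\rho$.

\subsection{Non-Resonant Sites}
Let $H_W=H_0+\tau U$ be the Hamiltonian \eqref{eq: hamiltonian} of the set $W$, with $H_0$ its onsite part.
We regard $\psi$ and $\overline\psi$ as independent complex variables. We denote by $\cD(s)$ the open polydisc of radius $s$ in these $2|W|$ variables, and by $\Omega(s)$ its real part, on which $\overline\psi$ is the conjugate of $\psi$.

Let $\cA_j$ be the space of finite sums of holomorphic functions with the following two properties: each depends only on a connected set of at most $j+1$ sites of $W$, and each has a harmonic $k$ with $|k|_1\le4j$.
Then $H_0\in\cA_0$, $U\in\cA_1$ and $\{\cA_i,\cA_j\}\subset\cA_{i+j}$.
Let $\cK_j\subset\Z^W$ be the set of nonzero harmonics that can occur in $\cA_j$.
Counting connected sets gives $|\cK_j|\le|W|C^j$, hence $|\cK_j|\le C^j$ for $j\ge n$.

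We say that $x$ is \emph{non-resonant} if $|k\cdot V|\ge2\delta$ for all $k\in\cK_n$.
Each $k\cdot V$ has a density bounded by that of $V_x$. Therefore
\begin{equation}\label{eq: probability resonant}
    \Proba(x\text{ is resonant}) \;\le\; C^n\delta \;\le\; \delta^{1/2}.
\end{equation}
From now on we assume that $x$ is non-resonant.

\subsection{Change of Variables}

\begin{proposition}\label{pro: birkhoff}
There is a real canonical transformation $\Phi$, holomorphic on $\cD(7r)$ together with its inverse, with the following properties.
\begin{enumerate}
    \item $\Phi$ and $\Phi^{-1}$ move each coordinate by at most $\alpha$. On $\cD(6r)$, the derivative of a coordinate of $\Phi^{-1}$ at site $y$ with respect to a variable at site $y'\ne y$ is bounded by $\alpha^{|y-y'|}$.
    \item On $\cD(7r)$, we have $H_W\circ\Phi=h+\sum_{j>n}P_j$ with $P_j\in\cA_j$ and $|P_j|\le\alpha^j$.
    \item The function $h\in\cA_n$ depends only on the actions. For complex $I$ with $\max_y|I_y|\le40r^2$,
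    \begin{equation}\label{eq: hessian}
        \big|\rho^{-1}\partial_{I_y}\partial_{I_{y'}}h-D_{yy'}\big| \;\le\; \tau^{1/2},
        \qquad D=\mathrm{Id}.
    \end{equation}
\end{enumerate}
\end{proposition}

In the sequel we use only that $D$ is a constant symmetric matrix with $\frac16\le D\le1$.

\begin{proof}
Replace $\tau$ in $H_W$ by a complex variable $z$ with $|z|<\tau^{1/4}$. Let also the coefficient $\rho$ in $H_0$ range over the complex disc $|\rho|<\delta^{3/2}$, which contains its actual value.
By \eqref{eq: parameters}, we have $|k\cdot(V+\rho I)|\ge\delta$ on $\cD(8r)$ for all $k\in\cK_n$.

We construct maps $\phi_1,\dots,\phi_n$ such that
\[
    R^{(j)} \;=\; (H_0+zU)\circ\phi_1\circ\dots\circ\phi_j-H_0
\]
is bounded by $M_j=3^j\lambda^C\tau^{1/4}$ on $\cD(8r-2j)$, and such that its coefficient of $z^i$ lies in $\cA_i$ and depends only on the actions when $i\le j$.
This holds for $j=0$.

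Given $R^{(j-1)}$, let $f$ be its coefficient of $z^j$. Cauchy's estimate gives $|z^jf|\le M_{j-1}$. Define
\[
    S_j \;=\; \sum_{k\in\cK_j}\frac{\imag f_k}{k\cdot(V+\rho I)} \;\in\; \cA_j .
\]
Then $\{S_j,H_0\}=f_0-f$ by \eqref{eq: bracket with actions}, and $|z^jS_j|\le C^n\tau^{1/4}/\delta\le\tau^{1/8}$.
By Cauchy's estimate again, the flow $\phi_j^s$ generated by $z^jS_j$ is defined on $\cD(8r-2j)$ for $|s|\le1$, and it moves each coordinate by at most $\tau^{1/8}$.
With $\phi_j=\phi_j^1$,
\[
    R^{(j)} \;=\; R^{(j-1)}\circ\phi_j+\int_0^1\dd s\,z^j(f_0-f)\circ\phi_j^s .
\]
This is bounded by $3M_{j-1}$. The coefficients of order less than $j$ are unchanged, that of order $j$ becomes $f_0$, and the Lie series shows that the coefficient of $z^i$ stays in $\cA_i$.

Let $\Phi=\phi_1\circ\dots\circ\phi_n$. On $\cD(7r)$, the coordinates of $\Phi^{\pm1}-\mathrm{id}$ are bounded by $n\tau^{1/8}\le1$ and vanish at $z=0$.
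By the Lie series, the coefficient of $z^i$ in a coordinate at site $y$ depends only on sites within distance $i$ of $y$.
The Schwarz lemma in $z$, evaluated at $z=\tau$, now gives item 1.

Let $P_j$ be the term of order $j$ in $R^{(n)}$, at $z=\tau$. Since $M_n\le1$, we have $|P_j|\le\alpha^j$. This gives item 2, with $h=H_0+\sum_{j\le n}P_j$.

For $j\le n$, $P_j$ is a holomorphic function of $I$ for $\max_y|I_y|<49r^2$. Its second derivatives are thus bounded by $\alpha^j$ for $\max_y|I_y|\le40r^2$.
They vanish at $\rho=0$, because all Hamiltonians in the construction are then quadratic in $(\psi,\overline\psi)$.
By the Schwarz lemma in $\rho$, they are bounded by $\alpha^j\rho\,\delta^{-3/2}$. Summing over $j\ge1$ gives \eqref{eq: hessian}.
\end{proof}

\section{An Invariant of the Resonant Dynamics}\label{sec: invariant}

Let $\hat h=h/\rho$ and $w=\nabla\hat h$. By \eqref{eq: hessian},
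\begin{equation}\label{eq: convexity}
    \tfrac18 \;\le\; \nabla^2\hat h \;\le\; 2
    \qquad\text{on}\quad \mathcal Q=[-36r^2,36r^2]^W .
\end{equation}
In this section the actions may be negative, and $|\cdot|$ is the Euclidean norm on $\R^W$.

Let $\ell=6mn$. Let $\cK$ be the set of nonzero vectors whose support has diameter at most $\ell$ and which can be written as
\begin{equation}\label{eq: harmonics}
    k_1+\dots+k_p
    \qquad\text{with}\quad k_l\in\cK_{2ni_l},\quad i_l\ge1,\quad i_1+\dots+i_p\le m .
\end{equation}
These are the harmonics that we will meet in Section~\ref{sec: concluding}. They satisfy $|k|\le K:=8mn$.
Set $\Gamma=10K$ and $\eta_*=\eta^{7/8}$. Both $|\cK|$ and $2K\Gamma^m$ are at most $C^{mn}$, so \eqref{eq: parameters} gives
\begin{equation}\label{eq: counting}
    |\cK|\le\eta^{-1/8},
    \qquad 2K\Gamma^m\eta\le\eta_*,
    \qquad \lambda^C\le\eta^{-1/8}.
\end{equation}
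We define the set of resonances at $I$, and the open set where there are few of them, by
\begin{align*}
    \cR(I,s) \;&=\; \{k\in\cK:|k\cdot w(I)|\le s\},\\
    \cG \;&=\; \{I\in(-20r^2,20r^2)^W:\rank\cR(I,2\eta_*)<m\}.
\end{align*}

A resonant term with harmonic $k$ moves the actions in the direction $k$.
The next result provides a local approximation of $I_x$ that is insensitive to all such moves.

\begin{proposition}\label{pro: invariant}
There is a smooth function $F$ on $(-20r^2,20r^2)^W$ such that:
\begin{enumerate}
    \item $|F-I_x|\le\eta_*$, and the derivatives of $F$ of order $j\le m+1$ are bounded by $\lambda^C(\lambda^C/\eta)^j$.
    \item If $I\in\cG$ and $k\in\cR(I,\eta)$, then $k\cdot\nabla F(I)=0$.
    \item If $I\in\cG$ and $|y-x|>L/4$, then $\partial_{I_y}F(I)=0$.
\end{enumerate}
\end{proposition}

\subsection{Optimal Frames}
Two vectors of $\cK$ are \emph{linked} if their supports are at distance at most $n$. The connected components of a subset of $\cK$ for this relation are its \emph{clusters}.
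A \emph{frame} is a linearly independent subset $\bk\subset\cK$, possibly empty, whose clusters have at most $m$ elements each.

Let $v(\bk)$ be the volume of the parallelepiped spanned by $\bk$, with $v(\varnothing)=1$, and let
\[
    a(\bk) \;=\; \Gamma^{|\bk|}/v(\bk).
\]
The vectors are integer, so $1\le v(\bk)\le K^{|\bk|}$. Hence $10^{|\bk|}\le a(\bk)\le\Gamma^{|\bk|}$.
Different clusters $\bc$ of $\bk$ have disjoint supports and are therefore orthogonal. Thus
\begin{equation}\label{eq: weights}
    \sum_\bc a(\bc)^2 \;\le\; \prod_\bc a(\bc)^2 \;=\; a(\bk)^2 .
\end{equation}

From now on $I\in(-25r^2,25r^2)^W$. Let $\pi_\bk(I)$ be the unique minimizer of $\hat h$ on $(I+\spn\bk)\cap\mathcal Q$, and let
\[
    \Delta_\bk(I) \;=\; \hat h(I)-\hat h(\pi_\bk(I)).
\]
Each local term of $h$ involves sites at distance at most $n$ from each other, so it meets at most one cluster.
The minimization therefore splits over clusters: $\Delta_\bk=\sum_\bc\Delta_\bc$ and $\pi_\bk(I)-I=\sum_\bc(\pi_\bc(I)-I)$.
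With $\Pi_\bk$ the orthogonal projection on $\spn\bk$, \eqref{eq: convexity} implies
\begin{equation}\label{eq: energy gain}
    \min\big(1,\tfrac14|\Pi_\bk w|^2\big) \;\le\; \Delta_\bk \;\le\; 4|\Pi_\bk w|^2,
    \qquad
    |\pi_\bk(I)-I|^2 \;\le\; 16\Delta_\bk .
\end{equation}
For the first inequality, move from $I$ by a distance $\min(1,|\Pi_\bk w|/2)$ in the direction $-\Pi_\bk w$. The other two follow from strong convexity.

We define the \emph{score} of a frame at $I$ as
\[
    \sum_{\bc\text{ cluster of }\bk}\big(\eta^2a(\bc)^2-\Delta_\bc(I)\big),
\]
and we call a frame \emph{optimal} at $I$ if its score is maximal.
Every cluster $\bc$ of an optimal frame has a non-negative score, since it could otherwise be removed. As $\eta a(\bc)\le\eta\Gamma^m<1$, \eqref{eq: energy gain} yields
\begin{equation}\label{eq: optimal cluster}
    |\Pi_\bc w(I)| \;\le\; 2\eta a(\bc),
    \qquad
    |\pi_\bc(I)-I| \;\le\; 4\eta\Gamma^m \;\le\; \eta_*/2 .
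\end{equation}
By \eqref{eq: counting}, optimal frames are therefore contained in $\cR(I,\eta_*)$.
We say that $I$ is \emph{regular} if $\rank\cR(I,\eta_*)<m$. Regular points form an open set.

\begin{lemma}\label{lem: span}
If $I$ is regular and $\bk$ is optimal at $I$, then $\cR(I,2\eta)\subset\spn\bk$.
\end{lemma}

\begin{proof}
Suppose that $k\in\cR(I,2\eta)$ is not in $\spn\bk$. Since $|\bk|<m$, the set $\bk\cup\{k\}$ is a frame.
Let $\bn$ be the union, possibly empty, of the clusters of $\bk$ that are linked to $k$. In the new frame they merge into the cluster $\bn'=\bn\cup\{k\}$, and the other clusters are unchanged.

Write $a=a(\bn)\ge1$. By \eqref{eq: weights} and \eqref{eq: optimal cluster}, the score of $\bn$ is at most $\eta^2a^2$, and $|\Pi_\bn w|\le2\eta a$.
Let $k^\perp=k-\Pi_\bn k$ and $A=K\eta a/|k^\perp|\ge\eta a$. We have
\[
    |k^\perp\cdot w| \;\le\; |k\cdot w|+K|\Pi_\bn w| \;\le\; 4K\eta a,
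\]
and therefore
\[
    \Delta_{\bn'} \;\le\; 4|\Pi_{\bn'}w|^2 \;=\; 4|\Pi_\bn w|^2+4\frac{|k^\perp\cdot w|^2}{|k^\perp|^2} \;\le\; 80A^2 .
\]
On the other hand $v(\bn')=v(\bn)|k^\perp|$, so that $\eta^2a(\bn')^2=100A^2$.
The score of $\bn'$ is thus at least $20A^2>\eta^2a^2$. This contradicts the optimality of $\bk$.
\end{proof}

\subsection{Invariance and Locality}
Define the bounded measurable function
\[
    G(I) \;=\; \max\big\{(\pi_\bk(I))_x:\bk\text{ optimal at }I\big\}.
\]
At most one cluster of a frame affects the coordinate $x$. Hence $|G-I_x|\le\eta_*/2$ by \eqref{eq: optimal cluster}.

\begin{lemma}\label{lem: invariance}
Let $I$ be regular. Let $e$ be either an element of $\cR(I,2\eta)$ or the unit vector at a site $y$ with $|y-x|>L/4$.
Then $G(I+se)=G(I)$ for all small enough $|s|$.
\end{lemma}

\begin{proof}
Let first $e\in\cR(I,2\eta)$. There are finitely many frames and their scores are continuous. So for small $s$, a frame that is optimal at $I+se$ is also optimal at $I$.
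By Lemma~\ref{lem: span}, every frame $\bk$ optimal at $I$ has $e\in\spn\bk$. Thus $\pi_\bk(I+se)=\pi_\bk(I)$, and the score of $\bk$ changes by $\hat h(I)-\hat h(I+se)$.
This change is the same for all these frames. The set of optimal frames is therefore unchanged, and so is $G$.

For the second case, let $\cR_1$ be the cluster of $\cR(I,\eta_*)$ that contains the vectors with $k_x\ne0$. It is empty if there are none. Let $\cR_2$ be the rest of $\cR(I,\eta_*)$.
We claim that the vectors of $\cR_1$ are supported within distance $(4m+1)\ell$ of $x$.
Along a chain of linked vectors, the distance from $x$ to the support changes by at most $\ell+n\le2\ell$ per step.
If it reached $4m\ell$, then for each $0\le j<m$ some vector of the chain would be supported at distances between $4j\ell$ and $(4j+3)\ell$ from $x$.
These $m$ vectors would have disjoint supports, contradicting regularity.

For $I'$ close to $I$, we have $\cR(I',\eta_*)\subset\cR(I,\eta_*)$. The optimal frames at $I'$ are thus the maximizers of the score among frames contained in $\cR_1\cup\cR_2$.
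Such a frame is the union of an arbitrary frame $\bk_1\subset\cR_1$ and an arbitrary frame $\bk_2\subset\cR_2$. The scores of the two parts add, and $\bk_2$ does not affect the coordinate $x$.
Hence $G(I')$ is the maximum of $(\pi_{\bk_1}(I'))_x$ over the frames $\bk_1\subset\cR_1$ of highest score.
This depends only on the coordinates of $I'$ within distance $(4m+1)\ell+n\le C\lambda^3\le L/4$ of $x$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro: invariant}}
Fix a function $\vartheta:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$, with $|\vartheta^{(j)}|\le C^{j+1}j!^2$ for all $j$.
Let $\varphi(u)$ be the probability density on $\R^W$ proportional to $\prod_y\vartheta(4K|W|u_y/\eta)$, and set $F=G*\varphi$.
Item 1 follows from $|G-I_x|\le\eta_*/2$, on letting the derivatives act on $\varphi$ and using $j\le\lambda+1$.

On the support of $\varphi$ we have $|u|\le\eta/4K$. By \eqref{eq: convexity}, $|k\cdot w(I-u)-k\cdot w(I)|\le\eta/2$ for all $k\in\cK$.
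So if $I\in\cG$, all points in a neighborhood of the compact set $I-\operatorname{supp}\varphi$ are regular.
If moreover $k\in\cR(I,\eta)$, then $|k\cdot w|<2\eta$ on such a neighborhood.
By Lemma~\ref{lem: invariance}, $G$ is constant on every segment in this neighborhood that is parallel to $k$, or to the unit vector at a site $y$ with $|y-x|>L/4$.
Integrating against $\varphi$ gives items 2 and 3. \qed

\section{Probabilistic Bounds}

Let $W^+$ consist of $W$ and its neighbors in $\Lambda$. We consider the open set of configurations
\[
    \mathcal E \;=\; \big\{\psi:\ |\psi_y|<r\text{ for all }y\in W^+,\ \ I(\Phi^{-1}(\psi_W))\in\cG\big\}.
\]

\begin{proposition}\label{pro: probability}
$\mu(\mathcal E^c)\le C\eta^{5m/8}$.
\end{proposition}

\begin{proof}
By \eqref{eq: gibbs}, the condition on the amplitudes fails with probability at most $\lambda^C\ed^{-c\lambda^4}\le\eta^m$.

Now fix the variables outside $W$, with $|\psi_y|<r$ on $W^+\setminus W$.
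Let $\mathsf p$ be the product probability density on $\C^W$ proportional to $\exp(-\sum_yI_y-\beta H_0)$.
On $\Omega(r)$, which has $\mathsf p$-probability at least $\frac12$, the coupling terms that involve $W$ add up to at most $\tau\lambda^C$.
So the conditional density of $\mu$ is at most $C\mathsf p$ on $\Omega(r)$.
By Proposition~\ref{pro: birkhoff}, $\mathsf p\circ\Phi\le2\mathsf p$ on $\Omega(2r)$, and $\Phi$ preserves the volume.
It therefore suffices to bound the $\mathsf p$-probability that $I\in[0,4r^2]^W\setminus\cG$.
Under $\mathsf p$, the actions are independent and their densities are bounded by a constant.

Take $m$ independent vectors of $\cK$, and let $\mathsf K$ be the matrix having them as rows. Put $M=\mathsf KD$.
Then $\det(MM^{\mathsf T})\ge6^{-2m}\det(\mathsf{KK}^{\mathsf T})\ge6^{-2m}$.
Choose a set $S\subset W$ of $m$ columns for which $|\det M_S|$ is largest.
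The Cauchy-Binet formula gives $|\det M_S|\ge(6|W|)^{-m}$. By Cramer's rule, the entries of $X=M_S^{-1}M$ are bounded by $1$.

We have $\mathsf Kw=M_S\,XD^{-1}w$.
Fix the actions outside $S$. By \eqref{eq: hessian}, the Jacobian matrix of $I_S\mapsto XD^{-1}w$ differs from the identity by at most $\lambda^C\tau^{1/2}\le\frac12$ in norm.
This map is thus injective on $[0,4r^2]^S$, with Jacobian determinant at least $2^{-m}$.
It follows that
\[
    \mathsf p\big(I\in[0,4r^2]^W,\ |\mathsf Kw|_\infty\le2\eta_*\big) \;\le\; (C|W|\eta_*)^m .
\]
There are at most $|\cK|^m$ choices for $\mathsf K$, and \eqref{eq: counting} concludes the proof.
\end{proof}

\section{Concluding the Proof of Theorem~\ref{th: main}}\label{sec: concluding}

\subsection{Dressing the Invariant}
We apply Lemma~\ref{lem: expansion} on $\Omega(4r)$, with $h$ from Proposition~\ref{pro: birkhoff}, with $\nu=\eta$ and $B=\eta^{-5}$, and with
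\[
    Q_i=\sum_{in<j\le(i+1)n}P_j,
    \qquad
    \|f\|_p=\sum_{j=0}^p\frac{\eta^{2j}}{j!}\sup_{\Omega(4r)}|\nabla^jf| .
\]
Here $|\nabla^jf|$ is the norm of the $j$th derivative as a multilinear form on Euclidean space.
These norms are submultiplicative and invariant under the torus.
Any first derivative satisfies $\|\partial f\|_{p-1}\le p\eta^{-2}\|f\|_p$, which gives the first bound in \eqref{eq: hypothesis 1}.
For holomorphic $f$, Cauchy's estimate gives $\|f\|_{m+1}\le2\sup_{\cD(7r)}|f|$. Hence
\begin{equation}\label{eq: tails}
    \sum_{j>in}\|P_j\|_{m+1} \;\le\; \alpha^{in} \;=\; (\nu B^{-4})^i,
\end{equation}
which gives the second bound.

To solve \eqref{eq: hypothesis 2}, let $\gamma(s)=(1-\vartheta(s))/s$ and take
\[
    Z_i=(\Psi_i)_0+\sum_{k\ne0}\vartheta\Big(\frac{k\cdot w}\eta\Big)(\Psi_i)_k,
    \qquad
    \chi_i=\frac1{\imag\rho\eta}\sum_{k\ne0}\gamma\Big(\frac{k\cdot w}\eta\Big)(\Psi_i)_k .
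\]
The equation in \eqref{eq: hypothesis 2} holds by \eqref{eq: bracket with actions}.

Let us check that only harmonics in $\cK$ occur in these sums.
By induction, $\Psi_i$ is a sum of terms that each have one harmonic and depend on a set of sites of diameter at most $(6i-4)n$. The same holds for $\chi_i$ and $Z_i$ with diameter $(6i-2)n$.
Indeed, the terms of $Q_i$ have diameter at most $(i+1)n$, diameters are subadditive under brackets, and multiplying a term of harmonic $k$ by a function of $k\cdot w$ adds at most $2n$.
Moreover, the nonzero harmonics of $Q_i$ lie in $\cK_{2ni}$. So those of $\Psi_i$ have the form \eqref{eq: harmonics} with $i_1+\dots+i_p\le i$, and they belong to $\cK$.

By \eqref{eq: hessian} and Cauchy's estimate, the derivatives in $\psi$ of $k\cdot w$ of order $1\le j\le m+1$ are bounded by $\lambda^{Cj}$.
By the chain rule, those of $\vartheta(k\cdot w/\eta)$ and $\gamma(k\cdot w/\eta)$ are bounded by $(\lambda^C/\eta)^j$. Both functions therefore have norm at most $3$.
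Since $3(|\cK|+1)/\rho\eta\le B$, the bounds in \eqref{eq: hypothesis 2} hold.

We now view the function $F$ of Proposition~\ref{pro: invariant} as a function of $\psi$. Then $\|F\|_{m+1}\le\lambda^C$, and \eqref{eq: bound E} gives
\begin{equation}\label{eq: dressed}
    \|\widetilde F-F\|_1\le\eta,
    \qquad
    |\widetilde F-I_x|\le2\eta_*,
    \qquad
    |\nabla\widetilde F|\le\lambda^C\eta^{-2}.
\end{equation}
Let $\mathcal O=\{\psi\in\Omega(4r):I(\psi)\in\cG\}$. On this open set, $F$ commutes with $h$. It also commutes with every $Z_i$, by \eqref{eq: bracket with actions} and item 2 of Proposition~\ref{pro: invariant}.
We use \eqref{eq: remainder} for the terms $P_j$ with $j\le(m+1)n$ and \eqref{eq: tails} for the others, and obtain
\begin{equation}\label{eq: almost commutes}
    |\{H_W\circ\Phi,\widetilde F\}| \;\le\; \lambda^CB^{-3}\eta^{m+1} \;\le\; \eta^{m+1}
    \qquad\text{on }\mathcal O .
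\end{equation}
Finally, a bracket with $\chi_j$ extends the range of dependence by at most $6jn$.
By item 3 of Proposition~\ref{pro: invariant}, the derivatives of $\widetilde F$ at sites $y$ with $|y-x|>L/2$ therefore vanish on $\mathcal O$, since $L/4+\ell\le L/2$.

\subsection{Proof of Theorem~\ref{th: main}}
The function $\zeta=\prod_{y\in W}\vartheta(I_y/2r^2)$ equals $1$ on $\Omega(r)$ and has compact support in $\Omega(2r)$. We define
\[
    \cI_x \;=\; I_x+\zeta\cdot\big(\widetilde F\circ\Phi^{-1}-I_x\big).
\]
By \eqref{eq: dressed} and Proposition~\ref{pro: birkhoff}, we have everywhere
\[
    |\cI_x-I_x| \;\le\; 2\eta_*+5r\alpha \;\le\; \tau^{1/2},
    \qquad
    |\nabla(\cI_x-I_x)| \;\le\; \eta^{-3}.
\]
With \eqref{eq: gibbs}, the last bound gives $\langle\{H,\cI_x\}^4\rangle^{1/4}\le\eta^{-4}$.

On $\mathcal E$, we have $\cI_x=\widetilde F\circ\Phi^{-1}$, and so
\[
    \{H,\cI_x\} \;=\; \{H_W\circ\Phi,\widetilde F\}\circ\Phi^{-1}+\{H-H_W,\widetilde F\circ\Phi^{-1}\}.
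\]
The first term is bounded by \eqref{eq: almost commutes}.
The second involves only derivatives of $\widetilde F\circ\Phi^{-1}$ at sites at distance $L$ from $x$.
By the locality of $\widetilde F$ and item 1 of Proposition~\ref{pro: birkhoff}, it is bounded by $\lambda^C\eta^{-2}\alpha^{L/2}\le\eta^{m+1}$.
The Cauchy-Schwarz inequality and Proposition~\ref{pro: probability} now give
\[
    \langle\{H,\cI_x\}^2\rangle \;\le\; \eta^{2m}+\eta^{-8}\mu(\mathcal E^c)^{1/2} \;\le\; \eta^{m/4} \;=\; \ed^{-\lambda nm/112}.
\]
Since $\lambda nm\ge c\lambda^2\ln(1/\rho)$, this proves \eqref{eq: quasi conserved} at every non-resonant site. The probability of this event is controlled by \eqref{eq: probability resonant}.

By the invariance of $\mu$,
\[
    \Big\langle\sup_{0\le t\le T}|\cI_x(t)-\cI_x(0)|\Big\rangle \;\le\; T\,\langle|\{H,\cI_x\}|\rangle \;\le\; T^{-2}.
\]
Markov's inequality and $T^{-1}\le\tau^{1/2}$ yield \eqref{eq: frozen}. \qed

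\subsection{The Klein-Gordon Lattice}\label{sec: kg}
To prove Remark~\ref{rem: kg}, set $\psi_y=(V_yq_y+\imag p_y)/\sqrt{2V_y}$.
The Hamiltonian \eqref{eq: kg} of the window becomes $H_0+\tau U$ with $H_0=\sum_yV_yI_y$ and $U\in\cA_1$.
The function $H-\sum_yI_y$ is even and convex, so \eqref{eq: gibbs} holds.
Items 1 and 2 of Proposition~\ref{pro: birkhoff} are proved as before, with denominators $k\cdot V$.

For item 3, note that $P_1=\tau U_0$, where the average $U_0$ is a polynomial of degree two in the actions.
Its Hessian is $D=\operatorname{diag}(3/(4V_y^2))+O(g_2)$, so $\frac16\le D\le1$ if $g_2$ is below a constant.
The terms $P_j$ with $2\le j\le n$ contribute at most $\alpha^2=\tau^{3/2}$ to each second derivative of $h$.
This gives \eqref{eq: hessian} with $\rho=\tau$.
The rest of the proof is unchanged, with $\mathsf p\propto\ed^{-H_0}$ in Proposition~\ref{pro: probability}.

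\section{Barriers in One Dimension}

We turn to Theorem~\ref{th: one dimension}. The parameters of Section~\ref{sec: low orders} are no longer in force.

\subsection{Decomposition of the Current at a Barrier}
Fix two intervals at distance $\Delta>0$ from each other, both of positive probability for $V_0$.
For each $n\ge1$, we subdivide them and find subintervals $J_n^-$ and $J_n^+$, one in each, of length at most $\Delta/8n$ and probability at least $c/n$.
We say that $x\in(2n+2)\Z$ is an \emph{$n$-barrier} if
\[
    V_y\in J_n^-\ \text{ for }x-n-1\le y<x,
    \qquad
    V_y\in J_n^+\ \text{ for }x\le y\le x+n .
\]
The windows $W_x=[x-n-1,x+n]$ are disjoint. These events are thus independent, with a common probability $p_n\ge(c/n)^{4n}$.
We fix $C_1$ such that
\[
    \xi_n \;:=\; (C_1n)^{6n} \;\ge\; n(2n+2)/p_n .
\]
A barrier will block the current for a time $\epsilon^{-n/2}$. This is much larger than the distance $\xi_n$ needed to find one, as long as $n$ is below a small power of $1/\epsilon$.

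\begin{lemma}\label{lem: barrier}
Let $n\le\epsilon^{-1/60}$ and let $x$ be an $n$-barrier whose window lies in the chain. There are polynomials $u_x$ and $g_x$ in the variables of $W_x$ such that
\begin{equation}\label{eq: decomposition}
    j_x=-\{H,u_x\}+g_x,
    \qquad
    \langle|\nabla u_x|^2\rangle\le1,
    \qquad
    \langle|\nabla g_x|^2\rangle\le\epsilon^n .
\end{equation}
If $M_x:=\sum_{y\in W_x}I_y\le1$, then $|u_x|\le M_x/8$ and $|g_x|\le\epsilon^{n/2}M_x$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem: expansion} with $m=n$, $\nu=\epsilon^{3/4}$ and $B=Cn^2$, and with
\[
    h=\sum_{y\in W_x}V_yI_y,
    \qquad Q_1=H_{W_x}-h,
    \qquad Q_i=0\ \ (i\ge2),
    \qquad F=\sum_{y=x}^{x+n}I_y .
\]
For a polynomial $f$ in $(\psi,\overline\psi)$, let $\|f\|_p$ be the sum of the moduli of its coefficients, where a monomial of degree $l$ carries the weight $(1+\frac p{n+1})^l$.
Then $\|\{f,g\}\|_{p-1}\le(n+1)^2\|f\|_p\|g\|_p$ and $\|Q_1\|_{n+1}\le Cn\epsilon\le\nu B^{-4}$. So \eqref{eq: hypothesis 1} holds.

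For a harmonic $k$, write $k_+=\sum_{y\ge x}k_y$. We take
\[
    Z_i=\sum_{k_+=0}(\Psi_i)_k,
    \qquad
    \chi_i=\sum_{k_+\ne0}\frac{(\Psi_i)_k}{\imag\,k\cdot V}.
\]
By induction, the monomials of $\Psi_i$ have degree between $2$ and $2i+2$, satisfy $\sum_yk_y=0$, and involve sites at distance at most $i$ from each other.
If $k_+\ne0$, the definition of a barrier gives
\[
    |k\cdot V| \;\ge\; \Delta-(2n+2)\frac\Delta{8n} \;\ge\; \frac\Delta2 .
\]
So \eqref{eq: hypothesis 2} holds. Moreover, $F$ commutes with $h$ and with every $Z_i$.

Set $u_x=\sum_{i=1}^nE_iF$ and $g_x=\{Q_1,E_nF\}$.
Every monomial of $\{\chi_j,F\}$ involves sites on both sides of the bond $(x-1,x)$. Hence $u_x$ depends only on the sites in $[x-n,x+n-1]$, and $\{H,u_x\}=\{H_{W_x},u_x\}$.
Since $j_x=\{H_{W_x},F\}$, the identity in \eqref{eq: decomposition} is \eqref{eq: remainder}.

By \eqref{eq: bound E}, $\|E_iF\|_1\le\nu^i$ for $1\le i\le n$, and so $\|g_x\|_0\le\nu^{n+1}$.
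All monomials have degree at least $2$, which gives the pointwise bounds.
The degrees of $E_iF$ and $g_x$ are at most $2i+2$ and $2n+4$.
By \eqref{eq: gibbs} and H\"older's inequality, for $1\le i\le n+1$ the gradient of a monomial of degree at most $2i+2$ has $L^2(\mu)$ norm at most $(Cn)^{3i}\le\epsilon^{-i/4}$.
This gives the bounds in \eqref{eq: decomposition}.
\end{proof}

\subsection{Proof of Theorem~\ref{th: one dimension}}
Given $t$, let $n\ge1$ be the smallest integer with $t\le\epsilon^{-n/2}$. Then $n\le\epsilon^{-\kappa/60}$.
If $n\ge2$, we have $t\ge\epsilon^{-n/4}$, and so $\xi_n^2\le\epsilon^{-\kappa n/4}\le t^\kappa$. In all cases
\begin{equation}\label{eq: choice of n}
    t\,\epsilon^{n/2}\le1,
    \qquad
    \xi_n^2\le Ct^\kappa .
\end{equation}

\paragraph{Conductivity.}
Let $x_0=1$, and let $x_1<x_2<\dots$ be the $n$-barriers whose windows lie in $\{1,\dots,N\}$.
Put $\ell_a=x_a-x_{a-1}$, and let $d_y$ be the distance from $y$ to the last $x_a\le y$. Then
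\[
    \sum_y(y-1)I_y \;=\; \sum_yd_yI_y+\sum_{a\ge1}\ell_a\sum_{y\ge x_a}I_y .
\]
Taking the bracket with $H$ and using \eqref{eq: decomposition}, we get $\sum_xj_x=\{H,\mathcal U\}+\mathcal V$ with
\[
    \mathcal U=\sum_yd_yI_y-\sum_{a\ge1}\ell_au_{x_a},
    \qquad
    \mathcal V=\sum_{a\ge1}\ell_ag_{x_a}.
\]
The function $\mathcal V$ is a time derivative, so $\langle\mathcal V\rangle=0$.
We use the invariance of $\mu$, the variance bound in \eqref{eq: gibbs} and the disjointness of the windows:
\[
    \Big\langle\Big(\int_0^t\dd s\sum_xj_x(s)\Big)^2\Big\rangle
    \;\le\; 8\Var_\mu\mathcal U+2t^2\Var_\mu\mathcal V
    \;\le\; C\sum_yd_y^2+C(1+t^2\epsilon^n)\sum_a\ell_a^2 .
\]
Now $\sum_a\ell_a^2\le\sum_y(d_y+1)^2$, and $\Mean(d_y+1)^2\le C\xi_n^2$ because barriers occur independently.
With \eqref{eq: choice of n}, this gives $\sigma(t)\le Ct^{\kappa-1}$.

\paragraph{Second moment.}
Let $\mathsf X$ be the smallest integer $X\ge1$ such that, for all $n'\ge1$ and $a\ge0$, each of the two intervals $\pm[2^aX\xi_{n'},2^{a+1}X\xi_{n'})$ contains the window of an $n'$-barrier.
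By independence,
\[
    \Proba(\mathsf X>X) \;\le\; 2\sum_{n',a}\ed^{-c2^aXn'} \;\le\; C\ed^{-cX}.
\]
We may assume $q_2(0)<\infty$. Then $q_2$ is locally bounded in time, because $|j_y|\le\tau(I_{y-1}+I_y)$.

Let $R=\mathsf X\xi_n$. For $a\ge0$, choose an $n$-barrier $x_a$ with window in $[2^aR,2^{a+1}R)$, and let $m_a$ be the sum of the actions in this interval. Define
\[
    S=\sum_{a\ge0}4^aR^2m_a,
    \qquad
    Y=\sum_{a\ge0}4^aR^2\Big(\sum_{y\ge x_a}I_y+u_{x_a}\Big).
\]
We have $\sum_{y\ge x_a}I_y\ge m_{a+1}$ and $|u_{x_a}|\le m_a/8$. Hence $S\le8(Y+R^2)$ and $Y(0)\le Cq_2(0)$.
By Lemma~\ref{lem: barrier},
\[
    \frac{\dd Y}{\dd t} \;=\; \sum_{a\ge0}4^aR^2g_{x_a} \;\le\; \epsilon^{n/2}S \;\le\; 8\epsilon^{n/2}(Y+R^2).
\]
Gronwall's lemma and \eqref{eq: choice of n} give
\[
    \sum_{y\ge0}y^2I_y(t) \;\le\; R^2+4S(t) \;\le\; C\big(q_2(0)+\mathsf X^2t^\kappa\big).
\]
The negative half-line is treated in the same way, with $\sum_{y<x_a}I_y-u_{x_a}$ in the definition of $Y$. \qed

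\end{document}
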